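\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Sh}{Sh}
\newenvironment{stm}[1]{{\bf #1.}\ \itshape}{\par\medskip}

\begin{document}
\setcounter{section}{-1}

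\title[Self-extensions of highest weight modules]
{On self-extensions of irreducible highest weight modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute $\Ext^1(L(\lambda),L(\lambda))$ for every highest weight $\lambda$
of every symmetrizable Kac-Moody algebra or contragredient Lie superalgebra.
It is the orthogonal complement to the support of the numerator of the
character. We also remove the boundedness assumption from the complete
reducibility theorem of Gorelik and Kac.
\end{abstract}

\maketitle

\section{Introduction}
Let $\fg=\fg(A,\tau)=\fn_-\oplus\fh\oplus\fn_+$ be the contragredient Lie
superalgebra defined by a symmetrizable complex matrix $A$ and a set $\tau$ of
odd indices. When $\tau$ is empty and $A$ is a generalized Cartan matrix, this
is a symmetrizable Kac-Moody algebra~\cite{K}. We write $\Delta$ for the set of
roots, $Q_+$ for the semigroup spanned by the simple roots, and $X^\perp$ for
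the orthogonal complement to $X\subset\fh^*$ with respect to the invariant form.

An irreducible highest weight module $L(\lambda)$ has no non-split
self-extension on which $\fh$ is diagonalizable. It may have other ones, and
they govern complete reducibility for modules on which $\fh$ is only locally
finite. Given an extension $0\to L(\lambda)\to E\to L(\lambda)\to0$, let $v$ be
the highest weight vector of the submodule and let $v'\in E_\lambda$ lift that
of the quotient. Then $hv'=\lambda(h)v'+\mu(h)v$ for some $\mu\in\fh^*$.
The assignment $E\mapsto\mu$ is an injective linear map~\cite[1.6]{GK2}
$$\Upsilon:\Ext^1_\fg(L(\lambda),L(\lambda))\to\fh^*.$$

Suppose for the moment that $\fg$ is a Kac-Moody algebra. Let $\Delta(\lambda)$
be the set of real roots $\alpha$ with
$\langle\lambda,\alpha^\vee\rangle\in\Z$, and let $\Delta_+(\lambda)$ be its
positive part. The weight $\lambda$ is {\em non-critical} if
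$2(\lambda+\rho,\alpha)\notin\Z_{>0}(\alpha,\alpha)$ for all positive imaginary
roots $\alpha$. The main theorem of Gorelik and Kac~\cite[Thm.~0.1]{GK2} gives
$\im\Upsilon=\Delta(\lambda)^\perp$, provided that $\lambda$ is non-critical and
$\langle\lambda+\rho,\alpha^\vee\rangle>0$ for all $\alpha\in\Delta_+(\lambda)$.
For other weights, and for superalgebras, they place $\im\Upsilon$ between two
subspaces, which differ in general~\cite[Prop.~2.3.5]{GK2}. Admissible modules
over superalgebras have since been studied in~\cite{GS},\cite{GK3}, and this
estimate is still used in recent work, for instance in~\cite{LW}. We know of
no determination of $\im\Upsilon$ for general $\lambda$, even when
$\dim\fg<\infty$.

Our answer holds for all $\fg(A,\tau)$ and all $\lambda$. Let
$$R=\prod_{\alpha\in\Delta_+\text{ even}}(1-e^{-\alpha})^{\dim\fg_\alpha}
\prod_{\alpha\in\Delta_+\text{ odd}}(1+e^{-\alpha})^{-\dim\fg_\alpha}$$
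be the Weyl denominator. Define the {\em numerator} of $L(\lambda)$ and its
support by
$$Re^{-\lambda}\ch L(\lambda)=\sum_{\beta\in Q_+}c_\beta(\lambda)e^{-\beta},
\qquad S(\lambda):=\{\beta\in Q_+|\ c_\beta(\lambda)\neq0\}.$$

\subsection{}\label{thm1}
\begin{stm}{Theorem}
For every $\lambda\in\fh^*$ the map $\Upsilon$ is an isomorphism
$$\Ext^1_\fg(L(\lambda),L(\lambda))\cong S(\lambda)^\perp.$$
\end{stm}

The weight may be singular, non-dominant or critical. The proof uses no
character formula, so it also applies where none is known. In the case treated
in~\cite[Thm.~0.1]{GK2} the numerator is the alternating sum over the integral
Weyl group (\cite{KW},\cite{GS}), whose support spans $\C\Delta(\lambda)$.

We obtain the self-extensions from a deformation of $L(\lambda)$ to all orders.
Set
$$\phi_\beta(\lambda):=2(\lambda+\rho,\beta)-(\beta,\beta).$$

\subsection{}\label{thm2}
\begin{stm}{Theorem}
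(i) The module $L(\lambda)$ has a flat deformation over the local ring of the
affine space $\lambda+S(\lambda)^\perp$ at $\lambda$. Every self-extension is
the restriction of this deformation to a tangent vector.

(ii) If $\ch L(\lambda+\mu)=e^\mu\ch L(\lambda)$, then $\mu\in S(\lambda)^\perp$.
Conversely, this equality holds for every $\mu\in S(\lambda)^\perp$ such that
$\phi_\beta(\lambda+\mu)\neq0$ for all $\beta\in Q_+\setminus\C S(\lambda)$.
\end{stm}

The remaining results concern Kac-Moody algebras. Following~\cite{GK2}, call
$\lambda$ and $L(\lambda)$ {\em weakly admissible} if $\lambda$ is non-critical
and $\langle\lambda+\rho,\alpha^\vee\rangle\geq0$ for all
$\alpha\in\Delta_+(\lambda)$. Call them {\em admissible} if, moreover, every
self-extension of $L(\lambda)$ splits over $[\fg,\fg]$. The last condition means
that $\im\Upsilon=\Delta^\perp$, see~\cite[2.3.6]{GK2}.

\subsection{}\label{cor3}
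\begin{stm}{Corollary}
(i) A weakly admissible weight $\lambda$ is admissible iff
$\C S(\lambda)=\C\Delta$.

(ii) Let $\fg$ be the non-twisted affinization of a simple Lie algebra
$\dot\fg\neq\fsl_2$ with lacety $r$, Coxeter number $h$ and dual Coxeter number
$h^\vee$. The module $L(k\Lambda_0)$ is admissible iff $k+h^\vee=p/q$ with
coprime positive integers $p,q$, where either $\gcd(q,r)=1$ and
$p\geq h^\vee-1$, or $r|q$ and $p\geq h-1$.
\end{stm}

Part (ii) was conjectured in~\cite[4.5.3]{GK2}, and checked there for
simply-laced $\dot\fg$.

An $\fh$-locally finite module is {\em bounded} if each of its generalized
weights lies below one of finitely many elements of $\fh^*$. A module is
{\em restricted} if each vector is killed by $\fg_\alpha$ for almost all
$\alpha\in\Delta_+$. By~\cite[Thm.~0.2]{GK2}, a bounded module with admissible
irreducible subquotients is completely reducible over $[\fg,\fg]$. Gorelik and
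Kac raise the problem of replacing ``bounded'' by ``restricted'', and obtain
results in the integrable case and in the affine case. We solve it in general.

\subsection{}\label{thm4}
\begin{stm}{Theorem}
Let $\fg$ be a symmetrizable Kac-Moody algebra, and let $M$ be a restricted
$\fh$-locally finite $\fg$-module. If every irreducible subquotient of $M$ is an
admissible highest weight module, then $M$ is completely reducible over
$[\fg,\fg]$.
\end{stm}

\subsection{}
Section~\ref{s1} proves the inclusion $\im\Upsilon\subset S(\lambda)^\perp$ by a
trace computation of Freudenthal's type. The opposite inclusion is the main
point. In Section~\ref{s2} we express weight multiplicities through intersection
cohomology of hyperplane arrangements; this link is due to
Schechtman-Varchenko~\cite{SV} and Khoroshkin-Varchenko~\cite{KV}.
In Section~\ref{s3} we use purity and the hard Lefschetz theorem to show that
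certain multiplicities cannot jump. The idea of putting a mixed Hodge structure
on a deformation by a Jordan block comes from Beilinson and
Bernstein~\cite{BB}. Section~\ref{s4} contains the proofs of
\ref{thm1}--\ref{cor3} and examples. Section~\ref{s5}, which is independent of
the others, proves Theorem~\ref{thm4}.

All algebras are over $\C$, and morphisms of modules are even.

\section{The Casimir operator and the upper bound}\label{s1}
This section fixes the notation and establishes the easier half of
Theorem~\ref{thm1}.

\subsection{Notation}\label{not}
Rescaling the rows, we assume that $A=(b_{ij})_{i,j\in I}$ is symmetric. Then
$(\alpha_i,\alpha_j)=b_{ij}$, $2(\rho,\alpha_i)=b_{ii}$ and
$[e_i,f_j]=\delta_{ij}h_{\alpha_i}$, where $h_\nu\in\fh$ corresponds to
$\nu\in\fh^*$ under the form. The parity of $\beta\in Q_+$ is denoted by
$p(\beta)$, and $\gamma\leq\beta$ means $\beta-\gamma\in Q_+$. Set
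$$m_\beta(\lambda):=\dim L(\lambda)_{\lambda-\beta}.$$

A {\em word of weight $\beta$} is a sequence $w=(w_1,\dots,w_N)$ in $I$ with
$\sum\alpha_{w_j}=\beta$. Define a matrix $G_\beta$, indexed by such words, by
$$e_{w'_N}\cdots e_{w'_1}f_{w_1}\cdots f_{w_N}v=G_\beta(w,w')v,$$
where $v$ is the highest weight vector. Its rank is $m_\beta(\lambda)$. Its
entries are homogeneous polynomials of degree $N$, with integer coefficients, in
the $b_{ij}$ and the numbers $l_i:=(\lambda,\alpha_i)$.

Keeping $I$ and $\tau$ fixed, we therefore regard $m_\beta$ as a function on the
vector space $\cP$ of pairs $\xi=(b,l)$, where $b$ is a symmetric matrix and
$l\in\C^I$. This function is invariant under non-zero dilations, and the sets
$\{m_\beta\leq r\}$ are Zariski closed and defined over $\Q$. On any affine
subspace $m_\beta$ attains its maximum on a dense Zariski open subset. We call
this maximum the {\em generic value}. Note that $\phi_\beta$ is a linear form on
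$\cP$ with integer coefficients.

\subsection{}
Choose dual bases $\{h_i\},\{h^i\}$ of $\fh$. For $\alpha\in\Delta_+$ choose dual
bases $\{e_{\alpha,k}\},\{f_{\alpha,k}\}$ of $\fg_{\pm\alpha}$, so that
$[e_{\alpha,k},f_{\alpha,k}]=h_\alpha$. The Casimir operator
$$\Omega=2h_\rho+\sum_ih_ih^i+2\sum_{\alpha,k}f_{\alpha,k}e_{\alpha,k}$$
commutes with $\fg$ on restricted modules. By the usual argument
(\cite[9.8]{K}),
\begin{equation}\label{cas}
c_\beta(\lambda)\neq0\ \Longrightarrow\ \phi_\beta(\lambda)=0.
\end{equation}

\subsection{}\label{upper}
\begin{stm}{Proposition}
One has $\im\Upsilon\subset S(\lambda)^\perp$.
\end{stm}
\begin{proof}
Let $E$ be a self-extension with $\Upsilon(E)=\mu$, and let $t$ be the
composition $E\to L(\lambda)\to E$. Each generalized weight space
$E_{\lambda-\beta}$ is free of rank $m_\beta=m_\beta(\lambda)$ over
$D:=\C[t]/(t^2)$. Since $v'$ generates $E$ over $U(\fg)\otimes D$, the algebra
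$\fh$ acts on $E_{\lambda-\beta}$ by $\lambda+t\mu-\beta$, and $\Omega$ acts on
$E$ by $(\lambda+t\mu+2\rho,\lambda+t\mu)$. Let $T_{\alpha,k}(\beta)\in D$ be
the trace over $D$ of $f_{\alpha,k}e_{\alpha,k}$ on $E_{\lambda-\beta}$. Taking
the trace of $\Omega$ gives
$$2\sum_{\alpha,k}T_{\alpha,k}(\beta)
=\bigl(\phi_\beta(\lambda)+2t(\mu,\beta)\bigr)m_\beta.$$
The trace of $f_{\alpha,k}e_{\alpha,k}$ on $E_{\lambda-\beta}$ equals that of
$e_{\alpha,k}f_{\alpha,k}$ on $E_{\lambda-\beta+\alpha}$, so
$$T_{\alpha,k}(\beta)=(\lambda+t\mu-\beta+\alpha,\alpha)\,m_{\beta-\alpha}
+(-1)^{p(\alpha)}T_{\alpha,k}(\beta-\alpha).$$
Comparing the coefficients of $t$, we get
$$(\mu,\beta)m_\beta=\sum_{\alpha\in\Delta_+}(\mu,\alpha)\dim\fg_\alpha
\sum_{j\geq1}(-1)^{(j-1)p(\alpha)}m_{\beta-j\alpha}.$$
Let $\partial$ be the derivation $e^{-\beta}\mapsto(\mu,\beta)e^{-\beta}$, and let
$X=e^{-\lambda}\ch L(\lambda)$. The last formula reads
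$\partial X=-X\,\partial\log R$. Hence $\partial(RX)=0$, that is,
$(\mu,\beta)c_\beta(\lambda)=0$ for all $\beta$.
\end{proof}

\section{Multiplicities and intersection cohomology}\label{s2}
Here we give the numbers $m_\beta(\xi)$ a topological meaning, and use it to
compare arbitrary points of $\cP$ with rational ones. We write $\IC(\cL)$ for
the intermediate extension of a local system, shifted so as to be
perverse~\cite{BBD}. We write $\eu$ for the Euler characteristic, and set
$\ee(x):=\exp(2\pi\sqrt{-1}\,x)$.

\subsection{The complex of flag forms}\label{kv}
Let $\cC$ be a finite set of linear hyperplanes in $\C^N$, with complement $U$.
Let $\Sigma\subset GL_N(\C)$ be a finite group preserving $\cC$, and let
$a:\cC\to\C$ be a $\Sigma$-invariant function; its values are the
{\em exponents}. Let $\omega_H$ be the logarithmic differential of an equation
of $H$, and set $\omega=\sum a(H)\omega_H$. The local solutions of
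$du+u\omega=0$ form a $\Sigma$-equivariant local system $\cL$ on $U$.

For a $p$-element subset $T\subset\cC$, let $\omega_T$ be the wedge product of
the $\omega_H$, $H\in T$, in some order, and let $\cA^p$ be the span of these
forms. The Shapovalov map of~\cite{SV} is
$$\Sh^p:(\cA^p)^*\to\cA^p,\qquad
F\mapsto\sum_{|T|=p}\Bigl(\prod_{H\in T}a(H)\Bigr)F(\omega_T)\,\omega_T.$$
The spaces $\cF^p:=\im\Sh^p$ form a subcomplex of
$(\cA^\bullet,\omega\wedge)$. The group $\Sigma$ acts on it by its natural
action on differential forms. We use the following result.

\medskip
\begin{stm}{Theorem \cite[Sections 5, 6]{KV}}
If the exponents are sufficiently close to zero, then
$H^{p-N}(\C^N,\IC(\cL))\cong H^p(\cF^\bullet)$ as $\Sigma$-modules.
\end{stm}

As the arrangement is conical, the left-hand side is also the cohomology of the
stalk $\IC(\cL)_0$.

\subsection{Discriminantal arrangements}
Fix $\beta=\alpha_{i_1}+\dots+\alpha_{i_N}\in Q_+$ and $\xi=(b,l)\in\cP$. Let
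$z_1,\dots,z_N$ be the coordinates on $\C^N$, and put $z_0=0$. The arrangement
$\cC_\beta$ consists of the hyperplanes $z_j=z_k$, $0\leq j<k\leq N$, with the
exponents
$$a_{0j}=a_{j0}=-l_{i_j},\qquad a_{jk}=b_{i_ji_k}\quad(j,k\geq1).$$
The sum of the exponents is $-\phi_\beta(\xi)/2$. Let $\cC'_\beta$ be the
subarrangement given by $j,k\geq1$.

Let $\Sigma=\Sigma_\beta$ be the group of permutations of $\{1,\dots,N\}$ which
preserve the function $j\mapsto i_j$. For $\sigma\in\Sigma$ let $\chi(\sigma)$ and
$\epsilon(\sigma)$ be the signs of the permutations induced on
$\{j|\ i_j\notin\tau\}$ and on $\{j|\ i_j\in\tau\}$, respectively. Thus
$\chi\epsilon=\sgn$. The $\chi$-isotypic part of a module $V$ is denoted
by $V^\chi$.

For $\tau=\emptyset$ the next lemma is contained in~\cite{SV}.

\subsection{}\label{top}
\begin{stm}{Lemma}
For the arrangement $\cC_\beta$ one has $\dim(\cF^N)^\chi=m_\beta(\xi)$.
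\end{stm}
\begin{proof}
Let $V$ be the vector space whose basis consists of the total orders $u$ on
$\{1,\dots,N\}$. Extend each order by making $0$ the largest element, and define
a $\Sigma$-invariant bilinear form on $V$ by
$$g(u,u')=\prod_{j=1}^N\ \sum_{k:\ k>_uj,\ k>_{u'}j}a_{jk}.$$
We show that both sides of the lemma equal the rank of $g$ on $V^\epsilon$.

Listing the $i_j$ in the order $u$ gives a word $w(u)$. This identifies the words
of weight $\beta$ with the $\Sigma$-orbits of orders, and all orbits are free.
Let $\epsilon(u)$ be the sign of the permutation by which $u$ rearranges
$\{j|\ i_j\in\tau\}$. Moving the $e_i$ to the right one at a time, we find
$$G_\beta(w(u),w(u'))=(-1)^N\sum_{\sigma\in\Sigma}
\epsilon(u)\epsilon(\sigma u')\,g(u,\sigma u');$$
here $\sigma u'$ is the order in which the factors $f_{i_j}$ are removed. Up to a
non-zero factor, this is the matrix of $g$ in the basis
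$\sum_\sigma\epsilon(\sigma u)\,\sigma u$ of $V^\epsilon$.

On the other side, $N$ hyperplanes of $\cC_\beta$ are independent iff they are
the edges of a tree $T$ on $\{0,\dots,N\}$. Let $T(j)$ be the neighbour of $j$ on
the way to $0$. With a suitable choice of sign,
$$\omega_T=\frac{dz_1\wedge\dots\wedge dz_N}{\prod_{j}(z_j-z_{T(j)})}.$$
Define $F_u\in(\cA^N)^*$ by taking the iterated residue of the coefficient of
$dz_1\wedge\dots\wedge dz_N$ at $z_j=0$, with $j$ running in $u$-decreasing
order. Then $F_u(\omega_T)=1$ if $T(j)>_uj$ for all $j$, and $F_u(\omega_T)=0$
otherwise. Evaluation on the $N!$ paths with endpoint $0$ shows that the $F_u$
are linearly independent. They form a basis, because $\dim\cA^N=N!$
(see~\cite{OT}). Finally, $F_{u'}(\Sh^NF_u)=g(u,u')$ and
$\sigma F_u=\sgn(\sigma)F_{\sigma u}$. So the rank of $\Sh^N$ on the
$\chi$-part equals the rank of $g$ on $V^\epsilon$.
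\end{proof}

\subsection{}\label{rel}
Let $x_\beta(\xi)$ and $y_\beta(\xi)$ be the numbers $\eu\IC(\cL)_0^\chi$ for
$\cC_\beta$ and for $\cC'_\beta$, respectively, with $x_0=y_0=1$. The number
$y_\beta(\xi)$ depends only on $b$. Given $\beta$, call $\xi$ {\em small} if it
lies in a neighbourhood of $0\in\cP$ on which Theorem~\ref{kv} applies to
$\cC_\gamma$ and $\cC'_\gamma$ for all $\gamma\leq\beta$.

\medskip
\begin{stm}{Corollary}
For small $\xi$ one has
$x_\beta(\xi)=\sum_{\gamma\leq\beta}m_\gamma(\xi)\,y_{\beta-\gamma}(\xi)$.
\end{stm}
\begin{proof}
By Theorem~\ref{kv}, $x_\beta=\sum_p(-1)^{N-p}\dim(\cF^p)^\chi$, and similarly
for $y_\beta$. By Brieskorn's lemma~\cite{OT}, $\cA^p=\bigoplus\cA_X$, where $X$
runs over the intersections of codimension $p$ and $\cA_X$ is spanned by the
$\omega_T$ with $\bigcap_{H\in T}H=X$. The map $\Sh^p$ is block diagonal for this
decomposition.

Each $X$ has the form $\{0\}\times X'\subset\C^J\times\C^{J^c}$, where $J$ is the
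set of coordinates vanishing on $X$. Here $X'$ is an intersection of hyperplanes
of $\cC'_{\beta-\gamma}$, with $\gamma=\sum_{j\in J}\alpha_{i_j}$. The block of $X$
is the tensor product of the top degree block of $\cC_\gamma$ and the block of
$X'$. The group $\Sigma_\beta$ permutes transitively the sets $J$ with a given
$\gamma$, and the stabilizer is $\Sigma_\gamma\times\Sigma_{\beta-\gamma}$. It
remains to apply Frobenius reciprocity and Lemma~\ref{top}.
\end{proof}

\subsection{}\label{galois}
Denote by $\langle\xi\rangle$ the smallest linear subspace of $\cP$ which is
defined over $\Q$ and contains $\xi$. The following argument is in the spirit of
Simpson's work on jump loci~\cite{Si}.

\medskip
\begin{stm}{Lemma}
The number $m_\beta(\xi)$ is the generic value of $m_\beta$ on
$\langle\xi\rangle$.
\end{stm}
\begin{proof}
Write $\xi=\sum_{k=1}^r\theta_k\xi_k$, where the $\xi_k$ have integer coordinates
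and the $\theta_k\in\C$ are linearly independent over $\Q$. Then the $\xi_k$ span
$\langle\xi\rangle$. Let $\xi'=\sum\theta'_k\xi_k$, where the $\theta'_k$ are
algebraically independent over $\Q$. The value $m_\beta(\xi')$ is generic, so we
have to compare it with $m_\beta(\xi)$.

A non-zero polynomial in $\ee(c\theta_1/2),\dots,\ee(c\theta_r/2)$ is a non-zero
entire function of $c$. Hence these numbers are algebraically independent over
$\Q$ for all but countably many $c$, and the same is true for the $\theta'_k$.
Choose $c>0$ outside both exceptional sets, such that $c\xi$ and $c\xi'$ are
small. There is an automorphism of $\C$ which maps $\ee(c\theta_k/2)$ to
$\ee(c\theta_k'/2)$ for all $k$.

Consider one of the arrangements $\cC_\gamma,\cC'_\gamma$ with $\gamma\leq\beta$.
The group $\Sigma_\gamma$ acts freely on $U$. The form attached to $c\xi$ is
$\frac c2\sum\theta_k\,d\log g_k$, where $g_k$ is an invariant invertible function
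on $U$ which depends only on $\xi_k$. So the monodromy of $\cL$ along a loop in
$U/\Sigma_\gamma$ is a Laurent monomial in the $\ee(c\theta_k/2)$, and for $c\xi'$
it is the same monomial in the $\ee(c\theta'_k/2)$. The two equivariant local
systems thus differ by an automorphism of the field of coefficients. Therefore
$x_\gamma$ and $y_\gamma$ take the same values at $c\xi$ and $c\xi'$. By
Corollary~\ref{rel} and induction on $\gamma$, so does $m_\gamma$.
\end{proof}

\section{Stability of multiplicities}\label{s3}
The aim of this section is Proposition~\ref{key}, on which the construction of
self-extensions rests.

We view $\mu\in\C^I$ as the point $(0,\mu)$ of $\cP$, and set
$(\mu,\sum n_i\alpha_i)=\sum n_i\mu_i$. We say that $m_\gamma$ is {\em stable at
$\xi$ along $\mu$} if $m_\gamma(\xi)$ is the generic value of $m_\gamma$ on the
line $\xi+\C\mu$.

\subsection{}\label{key}
\begin{stm}{Proposition}
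Let $\beta\in Q_+\setminus\{0\}$, $\xi\in\cP$ and $\mu\in\Q^I$ satisfy
$\phi_\beta(\xi)=0$ and $(\mu,\beta)=0$. If $m_\gamma$ is stable at $\xi$ along
$\mu$ for all $\gamma<\beta$, then so is $m_\beta$.
\end{stm}

\subsection{Hodge theory}\label{hodge}
Let $Y$ be an irreducible projective variety of dimension $d$, and let $Y^\circ$
be a smooth dense open subset. We need two results of
Saito~\cite{Sa1},\cite{Sa2}.

(H1) If $\mathcal V$ is an admissible variation of mixed Hodge structure on
$Y^\circ$, then $\IC(\mathcal V)$ underlies a mixed Hodge module, functorially in
$\mathcal V$. The forgetful functor to perverse sheaves is exact and faithful. A
short exact sequence of mixed Hodge modules gives a long exact sequence of mixed
Hodge structures in hypercohomology.

(H2) Let $\cM$ be a rational local system on $Y^\circ$ with finite monodromy,
viewed as a variation of type $(0,0)$. Then $H^i:=H^i(Y,\IC(\cM))$ is pure of
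weight $d+i$. For an ample class $\eta$ and $i\geq0$, the map
$\eta^i:H^{-i}\to H^i$ is bijective.

Let $F\subset\C$ be a cyclotomic field. Let $O$ be the localization of $F[q]$ at
the ideal generated by $t:=q-1$, and let $\cK$ be the local system of rank one
over $O$ on $\C^*$ with monodromy $q$. Perverse sheaves over $O$ are taken for
the usual middle perversity.

\subsection{}\label{free}
\begin{stm}{Lemma}
Let $f:Y^\circ\to\C^*$ be a regular function, and let $\cM$ be an $F$-local system
on $Y^\circ$ with finite monodromy. Let $P$ be a perverse sheaf of $O$-modules on
$Y$ with $P|_{Y^\circ}=(\cM\otimes_Ff^*\cK)[d]$. Assume that $t:P\to P$ is
injective and that $P/tP\cong\IC(\cM)$. Then all the $O$-modules $H^i(Y,P)$ are
free.
\end{stm}
\begin{proof}
As a perverse sheaf over $F$, the quotient $P/t^nP$ is an iterated extension of
$n$ copies of $\IC(\cM)$. So it has no non-zero subobject or quotient supported
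on $Y\setminus Y^\circ$, and
$$P/t^nP=\IC(\cM\otimes_\Q f^*J_n),$$
where $J_n$ is the local system on $\C^*$ with fibre $\Q[q]/(t^n)$ and monodromy
$q$. The $J_n$ underlie the logarithmic variations of mixed Hodge structure.
These are admissible and fit into exact sequences
$0\to\Q(n)\to J_{n+1}\to J_n\to0$, with $J_1=\Q(0)$. Regard $\cM$ as a rational
local system. By (H1),
$$0\to\IC(\cM)(n)\to P/t^{n+1}P\to P/t^nP\to0$$
is an exact sequence of mixed Hodge modules.

By (H2) and induction on $n$, all weights of $H^i(Y,P/t^nP)$ are congruent to
$d+i$ modulo $2$. The connecting homomorphism maps this space to
$H^{i+1}(Y,\IC(\cM))(n)$, which is pure of weight $d+i+1-2n$. Hence it vanishes,
and
$$\dim_FH^i(Y,P/t^nP)=n\dim_FH^i(Y,P/tP)\quad\text{for all }n.$$
The left-hand side differs from $n\operatorname{rank}H^i(Y,P)$ by a bounded
quantity. So $\dim_FH^i(Y,P/tP)=\operatorname{rank}H^i(Y,P)$. Since
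$H^i(Y,P)/tH^i(Y,P)$ embeds into $H^i(Y,P/tP)$, the finitely generated module
$H^i(Y,P)$ has no torsion.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

\subsubsection{Reduction to rational $\xi$}
Set $V=\langle\xi\rangle$ and $V'=V+\C\mu$. A rational linear form which vanishes
at two points of $\xi+\C\mu$ vanishes on $V'$. So
$\langle\xi+s\mu\rangle=V'$ for all but countably many $s$. By
Lemma~\ref{galois}, $m_\gamma$ is stable at $\xi$ along $\mu$ iff its generic
values on $V$ and $V'$ coincide.

The same criterion holds for a point $\xi'\in V$ in place of $\xi$, and for all
$\gamma\leq\beta$, under two conditions. First, these $m_\gamma$ must take at
$\xi'$ their generic values on $V$. Second, they must take at some point of
$\xi'+\C\mu$ their generic values on $V'$. Both conditions hold on a dense
Zariski open subset of $V$, which contains rational points. Moreover,
$\phi_\beta$ vanishes on $V$. We may thus assume that $\xi$ is rational. After
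rescaling, $\xi$ is small and $\mu\in\Z^I$.

Choose a real $s$ such that $\xi+s\mu$ is small, $\ee(s)$ is transcendental, and
each $m_\gamma$, $\gamma\leq\beta$, takes at $\xi+s\mu$ its generic value on the
line. By Corollary~\ref{rel},
\begin{equation}\label{hyp}
x_\gamma(\xi+s\mu)=x_\gamma(\xi)\quad\text{for }\gamma<\beta,
\end{equation}
and it is enough to prove the same equality for $\gamma=\beta$.

\subsubsection{A family of perverse sheaves}
Let $\cL_0$ and $\cL_s$ be the local systems attached to $\cC_\beta$ at the points
$\xi$ and $\xi+s\mu$. From now on we twist their equivariant structures by
$\chi$, so that $\chi$-parts become invariants. Let
$\varpi:\C^N\setminus\{0\}\to\PP:=\PP^{N-1}$ be the projection.

Since $\phi_\beta(\xi)=0$, the sum of the exponents of $\cL_0$ is zero. Therefore
$\omega$ descends to $\bar U=\varpi(U)$, and $\cL_0=\varpi^*\bar\cL$. The sections
of $\bar\cL$ are spanned by the roots of an invariant rational function, because
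$\xi$ is rational. So the equivariant local system $\bar\cL$ has finite monodromy
and is defined over a cyclotomic field $F$. Since $(\mu,\beta)=0$, the invariant
function $f=\prod z_j^{\mu_{i_j}}$ also descends to $\bar U$. The local system
$\cL_s$ is the twist of $\cL_0$ by $f^s$.

Consider the equivariant perverse sheaves on $\PP$
$$K=\IC(\bar\cL)\ \text{ over }F,\qquad
P=\IC(\bar\cL\otimes_Ff^*\cK)\ \text{ over }O,\qquad P_s=P\otimes_O\C,$$
where $O\to\C$ is the embedding $q\mapsto\ee(s)$. This embedding is flat, so
\begin{equation}\label{pull}
\IC(\cL_0)=\varpi^*K[1]\otimes_F\C,\qquad\IC(\cL_s)=\varpi^*P_s[1]
\qquad\text{on }\C^N\setminus\{0\}.
\end{equation}
The sheaf $P$ has no non-zero subobject or quotient supported on
$\PP\setminus\bar U$. Hence $t$ is injective on $P$, so that
$P/tP=P\otimes^L_OF$, and $P/tP$ has no such quotient either. This gives an exact
sequence of equivariant perverse sheaves
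\begin{equation}\label{Z}
0\to Z\to P/tP\to K\to0,
\end{equation}
where $Z$ is the largest subobject supported on $\PP\setminus\bar U$.

For an equivariant complex $M$ on $\PP$ or on $\C^N\setminus\{0\}$, let $M^\Sigma$
be the invariant part of its direct image on the quotient by $\Sigma$. The
quotient map is finite. So this functor is exact on perverse sheaves and
commutes with intermediate extension. The stalk of $M^\Sigma$ at the image of a
point $z$ is $(M_z)^{\Sigma_z}$, where $\Sigma_z$ is the stabilizer of $z$.

\subsubsection{Vanishing of $Z^\Sigma$}
Take $z\in\C^N\setminus\{0\}$. Let $J=\{j|\ z_j=0\}$ and
$\gamma=\sum_{j\in J}\alpha_{i_j}$, so that $\gamma<\beta$. Near $z$ the
arrangement $\cC_\beta$ is the product of $\cC_\gamma$ and $\cC'_{\beta-\gamma}$,
and $\Sigma_z$ is the product of $\Sigma_\gamma$ and a subgroup of
$\Sigma_{\beta-\gamma}$. The other hyperplanes do not pass through $z$. Their
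contribution to $\omega$ is the differential of a $\Sigma_z$-invariant
holomorphic function near $z$. By the K\"unneth formula,
$$\eu\IC(\cL_0)_z^{\Sigma_z}=x_\gamma(\xi)\,y,\qquad
\eu\IC(\cL_s)_z^{\Sigma_z}=x_\gamma(\xi+s\mu)\,y,$$
where $y$ depends only on $z$ and $b$. These two numbers are equal
by~(\ref{hyp}).

The complex $(P_{\varpi(z)})^{\Sigma_z}$ has finitely generated cohomology over
$O$. So its specializations to $F$ and to $\C$ have the same Euler
characteristic. Combining this with~(\ref{pull}) and~(\ref{Z}), we obtain
$\eu(Z_{\varpi(z)})^{\Sigma_z}=0$.

Thus all stalks of the perverse sheaf $(\varpi^*Z[1])^\Sigma$ have Euler
characteristic zero. This forces the sheaf to vanish. Indeed, at a general point
of a component of its support, a non-zero perverse sheaf has a non-zero stalk
concentrated in one degree. Hence $(Z_{\varpi(z)})^{\Sigma_z}=0$ for all $z\neq0$.
Since $\Sigma_z\subset\Sigma_{\varpi(z)}$, it follows that $Z^\Sigma=0$. In other
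words,
$$P^\Sigma/tP^\Sigma=K^\Sigma\quad\text{on }Y:=\PP/\Sigma.$$

\subsubsection{The stalk at the origin}
Let $Y^\circ$ be a smooth dense open subset of $\bar U/\Sigma$ over which
$\PP\to Y$ is \'etale. Lemma~\ref{free} applies to $P^\Sigma$, with
$\cM=\bar\cL^\Sigma|_{Y^\circ}$. So each $H^i:=H^i(\PP,P)^\Sigma$ is a free
$O$-module, of some rank $h^i$, and
$$H^i/tH^i=H^i(\PP,K)^\Sigma,\qquad H^i\otimes_O\C=H^i(\PP,P_s)^\Sigma.$$
The hyperplane class gives $O$-linear maps $\eta:H^i\to H^{i+2}$. For $i\leq-1$
they are injective modulo $t$, by (H2) applied to $K$. Hence they are injective,
and remain so after tensoring with $\C$.

Let $M$ be either $K$ or $P_s$. The Gysin sequence of the $\C^*$-bundle $\varpi$
is $\Sigma$-equivariant, and now yields
$$\dim H^i(\C^N\setminus\{0\},\varpi^*M[1])^\Sigma=h^{i+1}-h^{i-1}
\quad\text{for }i\leq-1.$$
The stalk of an intermediate extension at $0$ has no cohomology in degrees
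$i\geq0$. In degrees $i\leq-1$ its cohomology is that of a punctured ball around
$0$, which in our conical situation is that of $\C^N\setminus\{0\}$.
By~(\ref{pull}), the complexes $\IC(\cL_0)_0^\Sigma$ and $\IC(\cL_s)_0^\Sigma$
therefore have the same Betti numbers. Hence $x_\beta(\xi+s\mu)=x_\beta(\xi)$.
\qed

\section{Deformations of $L(\lambda)$}\label{s4}
We now deduce Theorems~\ref{thm1}, \ref{thm2} and Corollary~\ref{cor3}.

\subsection{}\label{semi}
\begin{stm}{Proposition}
If $\mu\in S(\lambda)^\perp$, then $m_\beta(\lambda+\mu)\leq m_\beta(\lambda)$ for
all $\beta\in Q_+$.
\end{stm}
\begin{proof}
The inequality is a Zariski closed condition on the numbers
$\mu_i=(\mu,\alpha_i)$. The image of $S(\lambda)^\perp$ in $\C^I$ is a subspace
defined over $\Q$. So we may assume that the $\mu_i$ are rational. We prove by
induction on $\beta$ that $m_\beta$ is stable at $\lambda$ along $\mu$. This is
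clear for $\beta=0$.

If $(\mu,\beta)=0$ and $\phi_\beta(\lambda)=0$, apply Proposition~\ref{key}.
Otherwise $\phi_\beta(\lambda+s\mu)\neq0$ for all but at most one $s$, and for
these $s$ we have $c_\beta(\lambda+s\mu)=0$ by~(\ref{cas}). Also
$c_\beta(\lambda)=0$. This follows from $\mu\in S(\lambda)^\perp$ if
$(\mu,\beta)\neq0$, and from~(\ref{cas}) if $\phi_\beta(\lambda)\neq0$. But
$c_\beta-m_\beta$ is a linear combination of the $m_\gamma$, $\gamma<\beta$, with
coefficients independent of the highest weight. So $m_\beta$ is stable.
\end{proof}

\subsection{Proof of Theorems~\ref{thm1} and~\ref{thm2}}
Let $B$ be the local ring of $\lambda+S(\lambda)^\perp$ at $\lambda$, with maximal
ideal $\mathfrak m$. Consider the Verma module over $\fg\otimes B$ with the
tautological highest weight, graded by $-Q_+$. Let $\tilde L$ be its quotient by
the largest graded submodule with zero component of degree $0$. The component of
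degree $-\beta$ of $\tilde L$ is isomorphic to the image of the matrix $G_\beta$
over $B$.

By Proposition~\ref{semi}, this matrix has the same rank $m_\beta(\lambda)$ over
the fraction field of $B$ and over its residue field. Hence its image is free of
rank $m_\beta(\lambda)$. The highest weight module
$\tilde L/\mathfrak m\tilde L$ thus has the character of $L(\lambda)$, so it is
$L(\lambda)$.

A vector $\mu\in S(\lambda)^\perp$ defines a homomorphism $B\to\C[t]/(t^2)$. The
corresponding base change of $\tilde L$ is a self-extension of $L(\lambda)$, and
$\Upsilon$ maps it to $\mu$. Together with Proposition~\ref{upper} and the
injectivity of $\Upsilon$, this proves Theorem~\ref{thm1} and
Theorem~\ref{thm2}~(i).

If $\ch L(\lambda+\mu)=e^\mu\ch L(\lambda)$, then $S(\lambda+\mu)=S(\lambda)$.
By~(\ref{cas}),
$2(\mu,\beta)=\phi_\beta(\lambda+\mu)-\phi_\beta(\lambda)=0$ for all
$\beta\in S(\lambda)$. Conversely, let $\mu$ satisfy the conditions of
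Theorem~\ref{thm2}~(ii). By~(\ref{cas}), $S(\lambda+\mu)\subset\C S(\lambda)$, so
$-\mu\in S(\lambda+\mu)^\perp$. Proposition~\ref{semi}, applied to both $\lambda$
and $\lambda+\mu$, gives $m_\beta(\lambda+\mu)=m_\beta(\lambda)$.
\qed

\subsection{Proof of Corollary~\ref{cor3}}
Part (i) is immediate from Theorem~\ref{thm1}.

For (ii), let $V^k$ be the universal vacuum module, and let $\dot\Pi$ be the set
of simple roots of $\dot\fg$. The numerator of $V^k$ is the Weyl denominator
$\dot R$ of $\dot\fg$. The part of the numerator of $L(k\Lambda_0)$ which is
supported on $\Z\dot\Pi$ is also $\dot R$. Since $\C\dot\Pi$ is a hyperplane in
$\C\Delta$, we conclude that for every $k\in\C$
$$\C S(k\Lambda_0)=\begin{cases}
\C\dot\Pi&\text{if $V^k$ is irreducible},\\
\C\Delta&\text{otherwise}.\end{cases}$$
By~\cite{GK1}, $V^k$ is reducible iff $r(k+h^\vee)$ is a non-negative rational
number which is not of the form $1/n$, $n\in\Z_{>0}$.

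By~\cite[Prop.~4.5.1]{GK2}, $L(k\Lambda_0)$ is weakly admissible at the levels
listed in (ii), and is not admissible at the other levels. At a listed level
$p\geq2$, because $\dot\fg\neq\fsl_2$. As $p$ divides the numerator of $rp/q$, the
module $V^k$ is reducible. So $L(k\Lambda_0)$ is admissible by (i).
\qed

\subsection{Examples}
For finite-dimensional and affine Lie algebras and non-critical $\lambda$, the
numerator is given by Kazhdan-Lusztig polynomials (see~\cite{KT} and the
references there). This makes Theorem~\ref{thm1} explicit.

\subsubsection{}
Suppose, in this setting, that $\lambda+\rho$ is regular. Set
$$C(\lambda)=\{\alpha\in\Delta_+(\lambda)|\
\langle\lambda+\rho,\alpha^\vee\rangle>0\}.$$
Up to sign, the coefficients of the numerator are the values at $1$ of the
ordinary or inverse Kazhdan-Lusztig polynomials of the integral Weyl group.
These values are positive for comparable elements. So $S(\lambda)$ contains a
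non-zero multiple of each root in $C(\lambda)$. Since
$C(\lambda)^\perp\subset\im\Upsilon$ by~\cite[Prop.~2.3.5]{GK2}, we get
$\Ext^1_\fg(L(\lambda),L(\lambda))\cong C(\lambda)^\perp$, whether or not
$\lambda$ is dominant.

\subsubsection{}
Let $\fg=\fsl_4$, and let $\lambda+\rho$ be the second fundamental weight. The
numerator is $(1-e^{-\alpha_2})(1-e^{-\alpha_1-\alpha_2-\alpha_3})$, so the space
of self-extensions is one-dimensional. The bounds of~\cite[Prop.~2.3.5]{GK2} are
here $0$ and $\alpha_2^\perp$, and neither is attained.

\section{Complete reducibility of restricted modules}\label{s5}
Throughout this section $\fg$ is a symmetrizable Kac-Moody algebra with Weyl
group $W$, and $(\alpha_i,\alpha_i)\in\Q_{>0}$. If $\lambda$ is admissible, then
$\Delta(\lambda)$ spans $\C\Delta$, see~\cite[Cor.~3.4.1]{GK2}. In particular,
$\lambda$ takes rational values on all coroots.

The following lemma is related to Dyer's minimality theorem for the imaginary
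cone~\cite{D}.

\subsection{}\label{cone}
\begin{stm}{Lemma}
Let $A$ be indecomposable of indefinite type, and let $\Delta(\nu)$ span
$\C\Delta$. Then the closed convex cone $\Gamma$ spanned by $\Delta_+(\nu)$
contains a vector $\gamma$ with $(\gamma,\alpha_i)<0$ for all $i$.
\end{stm}
\begin{proof}
Set $E=\sum\R\alpha_i$ and $E_+=\sum\R_{\geq0}\alpha_i$. Let $Q^\vee$ be the coroot
lattice, and choose $d>0$ with $\langle\nu,dQ^\vee\rangle\subset\Z$, $d\in\Z$. The
elements of $W$ acting trivially on $Q^\vee/dQ^\vee$ preserve $\Delta(\nu)$. So
there is $n>0$ such that $w^n\Delta(\nu)=\Delta(\nu)$ for all $w\in W$.

Let $c\in W$ be a Coxeter element. By Ringel's theorem~\cite{R}, $c$ has on $E$ a
simple real eigenvalue $r>1$, and all its other eigenvalues have smaller modulus.
Thus $r^{-m}c^mx\to\ell(x)\zeta$ for all $x\in E$, where $\zeta$ is an eigenvector
and $\ell\neq0$ is a linear form. Taking for $x$ a real root with $\ell(x)\neq0$,
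and changing signs if necessary, we see that $\zeta$ is a limit of positive
multiples of distinct positive real roots. An element $u\in W$ makes only
finitely many positive roots negative. So $u\zeta\in E_+$.

Given $u\in W$, choose $\alpha\in\Delta(\nu)$ with $\ell(u^{-1}\alpha)>0$. The roots
$(ucu^{-1})^{nm}\alpha$ lie in $\Delta(\nu)$. After division by $r^{nm}$ they
converge to a positive multiple of $u\zeta$. Hence they are positive for large
$m$, and $u\zeta\in\Gamma$.

Since $c\zeta\neq\zeta$, the span of $W\zeta$ contains a simple root. As $A$ is
indecomposable, this span is $E$. So the interior $\Gamma_0$ of the convex cone
spanned by $W\zeta$ is a non-empty $W$-stable open cone contained in $\Gamma$. Let
$\gamma_1\in\Gamma_0\cap Q_+$ have minimal height. Then $(\gamma_1,\alpha_i)\leq0$
for all $i$. By~\cite[Thm.~4.3]{K}, there is $\gamma_0\in E$ with
$(\gamma_0,\alpha_i)<0$ for all $i$. Take $\gamma=\gamma_1+\varepsilon\gamma_0$ with
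small $\varepsilon>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm4}}
Let $v\in M$ be a non-zero generalized weight vector of weight $\nu$, and set
$M'=U(\fg)v$. We show that $M'$ is bounded. Then it is completely reducible over
$[\fg,\fg]$ by~\cite[Thm.~0.2]{GK2}, and so is $M$, which is a sum of such
submodules.

Let $X$ be the set of $\beta\in Q_+$ such that $L(\nu+\beta)$ is a subquotient of
$M'$. Every generalized weight of $M'$ is a weight of an irreducible subquotient.
So, if $X$ is finite, then $U(\fn_+)U(\fh)v$ has finitely many weights, and $M'$
is bounded.

It remains to prove that $X$ is finite. Write $\fg$ as an orthogonal direct sum of
indecomposable Kac-Moody algebras $\fg_j$, and accordingly $\beta=\sum\beta_j$.
For $\beta\in X$ the weight $\nu+\beta$ is admissible and
$\Delta(\nu+\beta)=\Delta(\nu)$. Hence $\Delta(\nu)$ spans $\C\Delta$, and
\begin{equation}\label{dom}
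(\nu+\beta+\rho,\alpha)\geq0\quad\text{for all }\alpha\in\Delta_+(\nu),\
\beta\in X.
\end{equation}
We check that each $\beta_j$ takes finitely many values.

\subsubsection{}
Let $\fg_j$ be of indefinite type. Take $\gamma$ as in Lemma~\ref{cone} for
$\fg_j$. By~(\ref{dom}), $-(\beta_j,\gamma)\leq(\nu+\rho,\gamma)$. This bounds the
height of $\beta_j$.

\subsubsection{}
Let $\fg_j$ be of finite or affine type. Since $M'$ is restricted, the Casimir
operator $\Omega_j$ of $\fg_j$ is a $\fg$-endomorphism of $M'$. We use Dixmier's
countability argument. The highest weights of the irreducible subquotients of
$M'$ lie in $\nu+\Z\Delta$, so $\Omega_j$ has countably many eigenvalues on these
subquotients. For any other $c\in\C$, the kernel and the cokernel of
$\Omega_j-c$ have no irreducible subquotient, so they are zero. As $M'$ has
countable dimension, the vectors $(\Omega_j-c)^{-1}v$ are linearly dependent.
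Hence a non-zero polynomial in $\Omega_j$ kills $v$, and therefore $M'$. It
follows that
\begin{equation}\label{quad}
2(\nu+\rho,\beta_j)+(\beta_j,\beta_j)
\end{equation}
takes finitely many values for $\beta\in X$. If $\fg_j$ is of finite type, the
form is positive definite, and we are done.

Let $\fg_j$ be affine, with minimal imaginary root $\delta$. Take a root
$\alpha\in\Delta(\nu)$ of $\fg_j$. Since $(\nu,\delta)$ is rational, there is
$d>0$ such that $\alpha+md\delta\in\Delta_+(\nu)$ for all large integers $m$.
By~(\ref{dom}), $(\nu+\rho,\delta)\geq0$. The inequality is strict, because
admissible weights are non-critical. Write $\beta_j=n\delta+\dot\beta$, where
$n\geq0$ and $\dot\beta$ lies in the real span of the underlying finite root
system. Then~(\ref{quad}) equals
$$2n(\nu+\rho,\delta)+2(\nu+\rho,\dot\beta)+(\dot\beta,\dot\beta),$$
which tends to infinity with the height of $\beta_j$. So $\beta_j$ again takes
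finitely many values.
\qed

\begin{thebibliography}{MMM}

\bibitem[BB]{BB} A.~Beilinson, J.~Bernstein, {\em A proof of Jantzen
conjectures}, Adv. Soviet Math. {\bf 16}, Part 1 (1993), 1--50.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, {\em Faisceaux
pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem[D]{D} M.~Dyer, {\em Imaginary cone and reflection subgroups of Coxeter
groups}, Dissertationes Math. {\bf 545} (2019).

\bibitem[GK1]{GK1} M.~Gorelik, V.~G.~Kac, {\em On simplicity of vacuum modules},
Adv. Math. {\bf 211} (2007), 621--677.

\bibitem[GK2]{GK2} M.~Gorelik, V.~G.~Kac, {\em On complete reducibility for
infinite-dimensional Lie algebras}, Adv. Math. {\bf 226} (2011), 1911--1972.
Numbering as in arXiv:0905.0893.

\bibitem[GK3]{GK3} M.~Gorelik, V.~G.~Kac, {\em (Quasi-)admissible modules over
symmetrizable Kac-Moody superalgebras}, arXiv:2512.00460.

\bibitem[GS]{GS} M.~Gorelik, V.~Serganova, {\em Snowflake modules and Enright
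functor for Kac-Moody superalgebras}, Algebra Number Theory {\bf 16} (2022);
arXiv:1906.07074.

\bibitem[K]{K} V.~G.~Kac, {\em Infinite-dimensional Lie algebras}, 3rd ed.,
Cambridge University Press, 1990.

\bibitem[KT]{KT} M.~Kashiwara, T.~Tanisaki, {\em Characters of irreducible modules
with non-critical highest weights over affine Lie algebras}, Representations and
Quantizations (Shanghai, 1998), China High. Educ. Press, 2000, 275--296.

\bibitem[KV]{KV} S.~Khoroshkin, A.~Varchenko, {\em Quiver $D$-modules and homology
of local systems over an arrangement of hyperplanes}, Int. Math. Res. Pap. (2006),
Art. ID 69590; arXiv:math/0510451.

\bibitem[KW]{KW} V.~G.~Kac, M.~Wakimoto, {\em Modular invariant representations of
infinite-dimensional Lie algebras and superalgebras}, Proc. Natl. Acad. Sci. USA
{\bf 85} (1988), 4956--4960.

\bibitem[LW]{LW} H.~Li, Q.~Wang, {\em Ordinary modules for affine vertex operator
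superalgebras}, arXiv:2610.01774.

\bibitem[OT]{OT} P.~Orlik, H.~Terao, {\em Arrangements of hyperplanes}, Springer,
1992.

\bibitem[R]{R} C.~M.~Ringel, {\em The spectral radius of the Coxeter
transformations for a generalized Cartan matrix}, Math. Ann. {\bf 300} (1994),
331--339.

\bibitem[Sa1]{Sa1} M.~Saito, {\em Modules de Hodge polarisables}, Publ. RIMS
{\bf 24} (1988), 849--995.

\bibitem[Sa2]{Sa2} M.~Saito, {\em Mixed Hodge modules}, Publ. RIMS {\bf 26}
(1990), 221--333.

\bibitem[Si]{Si} C.~Simpson, {\em Subspaces of moduli spaces of rank one local
systems}, Ann. Sci. \'Ecole Norm. Sup. {\bf 26} (1993), 361--401.

\bibitem[SV]{SV} V.~Schechtman, A.~Varchenko, {\em Arrangements of hyperplanes and
Lie algebra homology}, Invent. Math. {\bf 106} (1991), 139--194.

\end{thebibliography}
\end{document}
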